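\documentclass[a4paper,oneside,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\newtheorem{theointro}{Theorem}
\newtheorem{corintro}[theointro]{Corollary}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\calo}{\mathcal{O}}
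\newcommand{\AT}{\mathcal{AT}}

\title{Measure equivalence rigidity of outer automorphism groups of free products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G_0$ be any finitely generated torsion-free group, and let $n\ge 4$. We show that $\Out(G_0\ast F_n)$ is superrigid for measure equivalence: the only countable groups measure equivalent to it are those that are virtually isomorphic to it. All of its free ergodic probability measure-preserving actions are superrigid for orbit equivalence. It follows that the mapping class group of a closed orientable $3$-manifold is superrigid for measure equivalence whenever the manifold has torsion-free fundamental group and at least four $S^1\times S^2$ summands.
\end{abstract}

\section*{Introduction}

Measured group theory asks how much of a countable group is remembered by its class under \emph{measure equivalence}, Gromov's measurable counterpart of quasi-isometry \cite{Gro}.

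A \emph{coupling} of two countable groups $\Gamma$ and $\Lambda$ is a nonzero standard measure space with a measure-preserving action of $\Gamma\times\Lambda$, where each factor acts freely with a fundamental domain of finite measure. The groups are \emph{measure equivalent} when a coupling exists. This is the case when they are \emph{virtually isomorphic}, that is, commensurable up to finite kernels. A group $\Gamma$ is \emph{ME-superrigid} if every countable group measure equivalent to $\Gamma$ is virtually isomorphic to $\Gamma$.

Infinite amenable groups form a single class \cite{OW}. In contrast, strong rigidity theorems hold for higher rank lattices, by Furman \cite{Fur1}, and for products of negatively curved groups, by Monod and Shalom \cite{MS}. The first infinite ME-superrigid groups were found by Kida: they are the mapping class groups of non-exceptional surfaces \cite{Kid1}. Chifan and Kida added Torelli groups and surface braid groups \cite{CK}. Guirardel and Horbez proved the superrigidity of $\Out(F_n)$ for $n\ge 3$ \cite{GH2}, and Hensel and Horbez proved that of handlebody groups of genus at least $3$ \cite{HH}.

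The last two theorems are about mapping class groups of $3$-manifolds with free fundamental group: a handlebody and, up to a finite kernel, its double. By the prime decomposition theorem, the fundamental group of a general closed $3$-manifold is a free product. This raises the question of whether superrigidity is special to free groups, or is a feature of outer automorphism groups of free products in general. We prove that it is a general feature. Four cyclic factors force it, whatever the other torsion-free factors are.

\begin{theointro}\label{ti:main}
Let $G_0$ be a finitely generated torsion-free group, and let $n\ge 4$. Then $\Out(G_0\ast F_n)$ is ME-superrigid.
\end{theointro}

For example $G_0$ can be a torsion-free hyperbolic group, a right-angled Artin group, or a torsion-free lattice in a Lie group. But it need not have any geometry. Since $G_0$ embeds in $\Out(G_0\ast F_n)$, the latter group may fail to be boundary amenable, may contain products of arbitrarily many free groups, and may have infinite chains of centralizers. The proof therefore cannot rely on such finiteness properties. For trivial $G_0$ it gives a new and short route to the theorem of \cite{GH2} in rank $n\ge 4$. We do not treat factors with torsion or the case $n\le 3$.

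\paragraph*{Consequences.} Our first consequence is for closed $3$-manifolds.

\begin{corintro}\label{ci:manifold}
Let $M$ be a closed connected orientable $3$-manifold with torsion-free fundamental group. If at least four prime summands of $M$ are homeomorphic to $S^1\times S^2$, then its mapping class group $\Mod(M)$ is ME-superrigid.
\end{corintro}

The remaining summands are arbitrary aspherical manifolds: hyperbolic, Seifert fibered, solvable or non-geometric. As in \cite{Kid1,GH2,HH}, the proof also describes all orbit equivalences.

\begin{corintro}\label{ci:oe}
Let $G_0$ be a finitely generated torsion-free group, and let $n\ge 4$. Then every free ergodic probability measure-preserving action of $\Out(G_0\ast F_n)$ is OE-superrigid.
\end{corintro}

\paragraph*{Proof strategy.} Write $G=G_0\ast F_n$. By a principle of Furman \cite{Fur1}, in the form given by Kida \cite{Kid2}, it is enough to show that every coupling of $\Out(G)$ with itself comes from a countable set of commensurations. As in \cite{Kid1,GH2,HH}, we follow certain stabilizers through the coupling. The role of the nonseparating meridians in \cite{HH} is played here, as in \cite{GH2}, by the nonseparating splittings $G=A\ast\langle t\rangle$. The stabilizer $N$ of such a splitting has two commuting normal subgroups of twists, $t\mapsto at$ and $t\mapsto ta$. These subgroups are also central to the work of Horbez and Wade \cite{HoW} on the commensurator theorem of Farb and Handel \cite{FH}.

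We start from a dichotomy for groups with two commuting normal subgroups. Seen through a coupling, either one of the two subgroups fixes a free splitting, or the whole group almost preserves probability measures on free splittings. This combines boundary arguments of Adams \cite{Ada}, Kida \cite{Kid1}, and Bader and Furman \cite{BF} with geometric results from \cite{Hor,GH1,GHL,BGH}, which hold for arbitrary free products.

The proofs in \cite{Kid1,GH2,HH} go on to characterize stabilizers intrinsically. We do not attempt this, because centralizers in $G_0$ create further product-like subgroups over which we have no control. Instead we apply the dichotomy twice, once in each direction, and play the two outcomes against each other. The key tool is Proposition~\ref{prop:filling}. It says that a random set of splittings which is almost invariant under a group of twists has, with high probability, a very small pointwise stabilizer. We deduce that $N$ corresponds to a subgroup from a fixed countable list, without having to identify this subgroup.

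Finally, we replace the usual appeal to the automorphism group of a complex by an algebraic statement. Finitely many stabilizers of nonseparating splittings generate all the others under intersections and commensurators. Its proof imitates von Staudt's constructions in projective geometry. Couplings respect both operations, so only countably many correspondences can occur, and each of them is a commensuration.

\section{Free product and free splitting facts}

Throughout the paper, $G$ is a finitely generated torsion-free group with Grushko decomposition $G=G_1\ast\dots\ast G_k\ast F_n$, where the $G_i$ are freely indecomposable and noncyclic, $k\ge 0$, and $n\ge 4$. We write $\ad_g$ for conjugation by $g$.

\subsection{Free product background}

By the theorems of Kurosh and Grushko, an intersection of two free factors is a free factor, and a proper free factor of a finitely generated group has smaller rank. The trivial subgroup counts as a free factor. An element is \emph{primitive} if it generates an infinite cyclic free factor.

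A \emph{free factor system} is the set of conjugacy classes of the $A_i$ in a decomposition $G=A_1\ast\dots\ast A_r\ast F$, with $F$ free and the $A_i$ nontrivial and proper. These systems are ordered by inclusion up to conjugacy. Chains have bounded length, and the Grushko decomposition gives the smallest system. A system $\calf$ is \emph{sporadic} if the decomposition is $A_1\ast A_2$ or $A_1\ast\mathbb{Z}$. The group $\Out(G,\calf)$ consists of the outer automorphisms that preserve each conjugacy class in $\calf$.

A \emph{free splitting} is a minimal $G$-action with trivial edge stabilizers on a simplicial tree other than a point, up to equivariant homeomorphism. It is \emph{relative to $\calf$} if the groups in $\calf$ are elliptic. There are countably many free splittings. For $\varphi\in\Aut(G)$, the splitting $\varphi T$ is the tree $T$ on which $g$ acts as $\varphi^{-1}(g)$.

The next statement collects everything we use from the theory of relative Outer space. It involves no assumption on the groups in $\calf$.

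\begin{theo}\label{theo:geometry}
Let $\calf$ be a nonsporadic free factor system. The group $\Out(G,\calf)$ acts by homeomorphisms on a compact metrizable space $\calo_\calf$, preserving a Borel subset $\AT_\calf$, and it acts on a standard Borel space $\Delta_\calf$, so that the following hold.
\begin{enumerate}[(1)]
\item There is an equivariant Borel map from $\calo_\calf\setminus\AT_\calf$ to the set of nonempty finite sets of free factor systems strictly larger than $\calf$.
\item There is an equivariant Borel map $\AT_\calf\to\Delta_\calf$.
\item There is an equivariant Borel map from the set of triples of distinct points of $\Delta_\calf$ to the set of nonempty finite sets of free splittings relative to $\calf$.
\item There are Borel maps $\theta_i$ from $\Delta_\calf$ to the set of probability measures on free splittings, such that $\|\theta_i(\Phi\delta)-\Phi\theta_i(\delta)\|_1\to 0$ for all $\Phi\in\Out(G,\calf)$ and $\delta\in\Delta_\calf$.
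\end{enumerate}
\end{theo}

Here $\calo_\calf$ is the projectivized closure of relative Outer space \cite{Hor}, and $\AT_\calf$ is the set of arational trees. The space $\Delta_\calf$ is the Gromov boundary of the relative free factor graph, a quotient of $\AT_\calf$. Assertions (1) and (2) are from \cite{GH1}; see \cite{GHL} for measurability. Assertion (3) is the barycenter map of Guirardel, Horbez and L\'ecureux \cite{GHL}. Assertion (4) is the construction of Bestvina, Guirardel and Horbez \cite[Sections~4 and~6]{BGH}.

\subsection{One-edge splittings and their twists}

A free splitting with one orbit of edges is either \emph{separating}, given by $G=B\ast B'$, or \emph{nonseparating}, given by $G=A\ast\langle t\rangle$ with vertex group $A$ and stable letter $t$. It is determined by the conjugacy classes of its vertex groups.

Let $\cals$ be the set of one-edge free splittings with no cyclic vertex group, equipped with a $G$-invariant orientation. We write $\bar T$ for $T$ with the opposite orientation. Every free splitting determines equivariantly a nonempty finite subset of $\cals$. Namely, take all its one-edge collapses, replace any splitting $A\ast\mathbb{Z}$ by the nonseparating splitting with vertex group $A$, and take both orientations.

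Let $\Delta$ be the disjoint union of all spaces $\Delta_\calf$, with its natural $\Out(G)$-action. We average the maps from Theorem~\ref{theo:geometry}(4) over the finitely many cosets of $\Out(G,\calf)$ in the stabilizer of $\calf$, and transport them along the orbit of $\calf$. This gives Borel maps $\theta_i:\Delta\to\Prob(\cals)$ with
\begin{equation}\label{eq:theta}
\|\theta_i(\Phi\delta)-\Phi\theta_i(\delta)\|_1\to 0\qquad\text{for all }\Phi\in\Out(G)\text{ and }\delta\in\Delta.
\end{equation}
We extend $\theta_i$ to nonempty finite subsets of $\Delta$ by averaging.

\paragraph*{Stabilizers.} Let $Q_T=Q_{\bar T}$ be the stabilizer of $T\in\cals$ in $\Out(G)$. Fix a positively oriented edge $e$ of $T$. The stabilizers $B$ and $B'$ of its endpoints are the \emph{origin group} and the \emph{terminal group} of $T$. In the nonseparating case $B=A$ and $B'=tAt^{-1}$. For $\bar T$ we use the reversed edge.

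Each representative of $\Phi\in Q_T$ induces an automorphism of the tree, and exactly one representative $\Phi_e$ fixes $e$. Restriction of $\Phi_e$ defines homomorphisms $r_T:Q_T\to\Aut(B)$ and $r_{\bar T}:Q_T\to\Aut(B')$. We put
\[K_T=\ker r_{\bar T}.\]
The following facts are standard; compare \cite{Lev}.

\begin{lemma}\label{lemma:stab}
Let $T\in\cals$.
\begin{enumerate}[(1)]
\item The map $r_T$ is onto, and $K_T,K_{\bar T}$ are infinite normal subgroups of $Q_T$ with trivial intersection.
\item For $b\in B$ there is a unique $\tau_b\in K_T$ with $r_T(\tau_b)=\ad_b$. It has a representative $\varphi_b$ which is the identity on $B$ and equals $\ad_{b^{-1}}$ on $B'$. For $\Phi\in Q_T$ one has $\Phi\tau_b\Phi^{-1}=\tau_{r_T(\Phi)(b)}$.
\item If $T$ is nonseparating, then $\tau:A\to K_T$ is an isomorphism. The outer classes of automorphisms that are the identity on $A$ form a group containing $K_TK_{\bar T}$ with index two.
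\item If $T'\in\cals\setminus\{T,\bar T\}$, then $B$ or $B'$ is not elliptic in $T'$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $T$ is separating, then $(r_T,r_{\bar T})$ identifies $Q_T$ with $\Aut(B)\times\Aut(B')$. The group $\Aut(B)$ is infinite. Indeed, if the center of $B$ has finite index, then $B$ is free abelian by Schur's theorem, and it has rank at least two.

If $T$ is nonseparating, the automorphisms $\Phi_e$ are exactly those that preserve $A$ and send $t$ into $tA$, and $A$ has trivial center. The automorphisms that are the identity on $A$ are given by $t\mapsto at^{\pm1}a'$ with $a,a'\in A$, and $\varphi_b$ is $t\mapsto b^{-1}t$. This proves (1) to (3).

For (4), the free factor system of a separating splitting is maximal. The only systems strictly above that of a nonseparating splitting are those of the splittings $A\ast\mathbb{Z}$, which we have excluded from $\cals$.
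\end{proof}

We call the $\tau_b$ the \emph{twists} of $T$. We write $\bar\tau_{b'}\in K_{\bar T}$, with $b'\in B'$, for the twists of $\bar T$.

\paragraph*{Projections.} Suppose that the origin group $B$ of $T$ is not elliptic in $T'\in\cals$. Let $U\subseteq T'$ be the minimal $B$-invariant subtree. As $B$ is torsion-free and noncyclic, and acts freely on edges, $U$ is not a line and $B$ is a nonamenable free product. In particular $B$ is generated by finitely many hyperbolic elements, and the only $B$-equivariant automorphism of $U$ is the identity.

Let $U'$ be the minimal subtree or the fixed vertex of $B'$ in $T'$. Both $U/B$ and $U'/B'$ are finite and $B\cap B'=\{1\}$, so $U\cap U'$ has finitely many edges. Hence the projection of $U'$ to $U$ is a finite tree. We denote its center by $p_T(T')\in U$. The stabilizer of this point in $B$ is a proper free factor of $B$.

\begin{lemma}\label{lemma:projection}
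In this situation, let $p=p_T(T')$.
\begin{enumerate}[(1)]
\item The minimal $B$-subtree of $\tau_bT'$ is canonically identified with $U$, and $p_T(\tau_bT')=bp$. In particular $\tau_bT'\mapsto bp$ is a well-defined $B$-equivariant map.
\item If $\Phi\in Q_T\cap Q_{T'}$ and $r_T(\Phi)=\ad_b$, then $bp=p$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $\varphi_bT'$ the group $B$ acts as in $T'$, while $B'$ acts through $bB'b^{-1}$. So $U$ is unchanged and $U'$ becomes $bU'$, which proves (1). In (2), the automorphism of $T'$ induced by $\Phi_e$ preserves $U$ and $U'$, hence fixes $p$. Its restriction to $U$ is $\ad_b$-equivariant, so it coincides with $b$.
\end{proof}

\begin{lemma}\label{lemma:two-powers}
Let a torsion-free group $B$ act on a tree $U$ with trivial edge stabilizers. Let $p\in U$, let $z\in B$ be hyperbolic, and let $w\in B$. If $w^mp=z^mp$ for two distinct integers $m\ge 1$, then $w=z$.
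\end{lemma}

\begin{proof}
We have $d(p,z^mp)=2d+m\ell$, where $\ell>0$ is the translation length of $z$ and $d$ is the distance from $p$ to its axis. All nontrivial powers of a nontrivial elliptic element have the same unique fixed point, so they move $p$ by the same amount. Therefore $w$ is hyperbolic, with the same values of $\ell$ and $d$. Looking at $[p,z^mp]$ for the larger $m$, we see that the two oriented axes share a segment of length at least $2\ell$. So $w^{-1}z$ fixes an edge.
\end{proof}

\subsection{Almost invariant measures}

A sequence $(m_j)$ of probability measures on a standard Borel $B$-space is \emph{almost invariant} if $\|bm_j-m_j\|\to 0$ for every $b\in B$, in total variation norm. This property passes to images under equivariant maps, and to normalized restrictions to invariant sets whose mass is bounded away from zero.

Total variation distances integrate over the fibers of an invariant Borel map. So if $B$ is finitely generated, one can select a fiber of such a map for each $j$, in such a way that the conditional measures still form an almost invariant sequence.

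\begin{lemma}\label{lemma:gap}
Let $B$ be a finitely generated nonamenable group. For each $j$, let $B$ act on a tree $U_j$ with trivial edge stabilizers and no global fixed point. Let $Y_j$ be an infinite $B$-orbit of points or of subtrees of $U_j$, no two of which share an edge. Then there is no almost invariant sequence $m_j\in\Prob(Y_j)$.
\end{lemma}

\begin{proof}
Suppose that there is one. Subdividing, we may assume that the points involved are vertices. Let $\varepsilon_j$ be the maximum of $\|bm_j-m_j\|$ over a fixed finite symmetric generating set. If $m_j$ has an atom of mass $a$, then for every $r$ there are $r$ points in its orbit of mass at least $a-r\varepsilon_j$. So $a\le 1/r+r\varepsilon_j$, and the largest mass of an atom tends to zero.

Thus $m_j\otimes m_j$ concentrates on pairs $(C,C')$ of distinct elements. Sending such a pair to the vertex of $C$ closest to $C'$ gives an almost invariant sequence of measures on the vertex sets of the $U_j$. All vertex orbits are infinite, so we can repeat the argument, now sending two distinct vertices $v,v'$ to the first edge of $[v,v']$. We obtain an almost invariant sequence on free $B$-sets, which contradicts nonamenability.
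\end{proof}

\begin{cor}\label{cor:gap}
Let $T\in\cals$ have origin group $B$.
\begin{enumerate}[(1)]
\item Every almost $Q_T$-invariant sequence $m_j\in\Prob(\cals)$ satisfies $m_j(\{T,\bar T\})\to 1$. If $T$ is nonseparating, almost invariance under $K_T$ is enough.
\item There is no almost invariant sequence for the action of $B$ by conjugation on the set of its nontrivial proper free factors.
\end{enumerate}
\end{cor}

\begin{proof}
By Lemma~\ref{lemma:stab}(4), the set $\cals\setminus\{T,\bar T\}$ is the union of two $Q_T$-invariant sets, where $B$, respectively $B'$, is not elliptic. They coincide if $T$ is nonseparating. On each of them, select orbits of the corresponding group of twists, and apply Lemmas~\ref{lemma:projection}(1) and~\ref{lemma:gap}.

For (2), a nontrivial proper free factor $C$ fixes a unique vertex in the Bass--Serre tree of a decomposition $B=C\ast C'$. So Lemma~\ref{lemma:gap} applies again.
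\end{proof}

\subsection{Filling sets of splittings}

Let $S\in\cals$ be nonseparating, with origin group $A$ and terminal group $A'$.

\begin{de}
A set $\calt\subseteq\cals$ is \emph{$S$-filling} if it has a finite subset whose pointwise stabilizer in $\Out(G)$ is virtually contained in $K_SK_{\bar S}$.
\end{de}

This is an open condition on $\calt\in 2^{\cals}$, and it does not depend on the orientation of $S$.

\begin{prop}\label{prop:filling}
There is no almost $K_S$-invariant sequence of probability measures on the space of subsets of $\cals$ that are neither $S$-filling nor contained in $\{S,\bar S\}$.
\end{prop}

The proof uses crossings of edges, as in the work of Scott \cite{Sco} and Guirardel \cite{Gui} on intersection numbers. Given a base vertex $o$, an edge $\epsilon$ of a free splitting cuts $G$ into two sets, according to the side of $\epsilon$ that contains $go$. These sets have finite coboundary in a Cayley graph of $G$, and changing $o$ alters them by finite sets. Two edges, in possibly different splittings, \emph{cross} if the four resulting intersections are infinite.

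Two subsets whose coboundaries lie in disjoint connected subgraphs are nested up to complementation. Hence a given edge crosses only finitely many edges of a given splitting.

\begin{lemma}\label{lemma:crossing}
Let $\calt\subseteq\cals$. Consider the graph whose vertices are the edges of the trees in $\calt$, with adjacency given by crossing. If a connected component is invariant under a finite-index subgroup $H$ of $A$, then $\calt$ is $S$-filling.
\end{lemma}

\begin{proof}
Let $\epsilon$ belong to this component. Join $\epsilon$ to $h\epsilon$ by a chain of crossings, for each $h$ in a finite generating set of $H$. These chains involve a finite set $F\subseteq\calt$. There are finitely many $G$-orbits of crossing pairs of edges in the trees of $F$. So a finite-index subgroup $D$ of the pointwise stabilizer of $F$ preserves each of these orbits.

Let $\Phi\in D$, and recall that $\Phi_\epsilon$ is the representative fixing $\epsilon$. If $\epsilon_1$ and $\epsilon_2$ cross, then $\Phi_{\epsilon_1}$ sends $(\epsilon_1,\epsilon_2)$ to a $G$-translate with the same first coordinate, hence to itself. So $\Phi_{\epsilon_1}=\Phi_{\epsilon_2}$. Following the chains, we get $\Phi_\epsilon=\Phi_{h\epsilon}=\ad_h\Phi_\epsilon\ad_h^{-1}$, that is, $\Phi_\epsilon(h)=h$. Thus $\Phi_\epsilon$ is the identity on $H$.

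Now $A$ is generated by elements that are hyperbolic in some free splitting of $G$, and roots of such elements are unique. So $\Phi_\epsilon$ is the identity on $A$, and Lemma~\ref{lemma:stab}(3) concludes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:filling}]
Enumerate the $K_S$-orbits in $\cals\setminus\{S,\bar S\}$, and choose a representative $S'$ of each. Neither $A$ nor $A'$ is elliptic in $S'$. Let $U\subseteq S'$ be the minimal $A$-subtree, and choose $z\in A'$ hyperbolic in $S'$. The attracting end of $z$ is not an end of $U$; let $q\in U$ be its projection. As in Lemma~\ref{lemma:projection}, we view $U$ as a subtree of every $\tau_aS'$. In that tree the attracting end of $z$ projects to $aq$. For an edge $e$ of $U$, let $e_a$ be the corresponding edge of $\tau_aS'$. We claim the following.
\begin{quote}
$(\ast)$ Suppose that the segment from $aq$ to $bq$ traverses an edge $e$, then a branch point of $U$, then an edge $f$. Then $e_a$ crosses $f_b$.
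\end{quote}
Indeed $A$ acts on $U$ in the same way in both trees. An $A$-orbit in $U$ has infinitely many points before $e$, infinitely many beyond $f$, and infinitely many in a branch between them. So three of the four intersections are infinite. For large $m$ the element $z^m$ lies before $e_a$ and beyond $f_b$, so the fourth is infinite too.

Let $\calt$ be as in the statement, and let $S'$ represent the first orbit that meets $\calt$. Put
\[Z=\{a\in A:\tau_aS'\in\calt\}.\]
Replacing $\calt$ by $\tau_b\calt$ does not change $S'$, and replaces $Z$ by $bZ$. Call an edge $e$ of $U$ \emph{deep} if there are $b,c\in Z$ such that the segment from $bq$ to $cq$ traverses, in this order, an edge $f$, a branch point, $e$, a branch point, and an edge $f'$. Two deep edges always admit common witnesses $b,c,f,f'$: take the outer ones. These serve for all edges in between, so the union $C$ of the deep edges is empty or a subtree.

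If $C$ is empty, then $Zq$ is bounded, because $U/A$ is finite and $U$ is not a line. In this case we attach to $\calt$ the center of $Zq$.

Suppose that $C$ is nonempty. Let $e$ be deep, with witnesses as above, and let $a\in Z$. By $(\ast)$, the edge $f_b$ crosses $f'_c$. Also $e_a$ crosses $f'_c$ or $f_b$, depending on the side of $e$ that contains $aq$. Using common witnesses, we see that all edges $e_a$ with $e\subseteq C$ and $a\in Z$ lie in one component of the crossing graph of $\calt$.

Let $H\subseteq A$ be generated by the elements $h$ such that $hC$ and $C$ share an edge. As $he_a=(he)_a$, the group $H$ preserves this component. By Lemma~\ref{lemma:crossing} it has infinite index in $A$. The set $HC$ is a subtree with stabilizer $H$, and its distinct $A$-translates share no edge. We attach $HC$ to $\calt$.

In both cases the assignment is Borel and $A$-equivariant. The representative $S'$ and the $A$-orbit of the attached point or subtree are invariant Borel functions of $\calt$. (In the second case, encode this orbit by the partition of the edges of $U$ that it induces.) Starting from an almost invariant sequence and selecting fibers of these functions, we obtain a sequence that contradicts Lemma~\ref{lemma:gap}.
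\end{proof}

\subsection{Infinite conjugacy classes}

For $H\subseteq\Out(G)$, let $\Comm(H)$ be the commensurator of $H$ in $\Out(G)$. A group is \emph{ICC} if all its nontrivial conjugacy classes are infinite.

\begin{lemma}\label{lemma:icc}
Let $S\in\cals$ be nonseparating, and let $\Sigma$ be a finite generating set of its origin group $A$, made of primitive elements.
\begin{enumerate}[(1)]
\item The group $\bigcap_{u\in\Sigma}\Comm\langle\tau_u\rangle$ preserves $\{S,\bar S\}$, and contains $K_{\bar S}$ with finite index.
\item The group $\Comm(K_S)$ contains $Q_S$ with finite index.
\item The group $\Out(G)$ is ICC.
\end{enumerate}
\end{lemma}

Such a set $\Sigma$ exists: write $A=\langle x\rangle\ast D$, and take $x$ together with the products of $x$ with generators of $D$.

\begin{proof}
Suppose that $S'\notin\{S,\bar S\}$ is fixed by a nontrivial power of each $\tau_u$. By Lemma~\ref{lemma:projection}, a nontrivial power of each $u$ fixes $p_S(S')$. Then each $u$ does, which is absurd since $A$ is not elliptic. So $S$ and $\bar S$ are the only splittings with this property, and the groups in (1) and (2) preserve $\{S,\bar S\}$. This proves (2). It also proves (1), because $\Phi\in Q_S$ commensurates $\langle\tau_u\rangle$ if and only if $r_S(\Phi)(u)=u^{\pm 1}$.

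An element $\Phi$ with finite conjugacy class centralizes a nontrivial power of each $\tau_u$. So it preserves $\{S,\bar S\}$, and it does not exchange $K_S$ and $K_{\bar S}$. Hence $\Phi\in Q_S$ and $r_S(\Phi)=1$. Symmetrically $r_{\bar S}(\Phi)=1$, so $\Phi=1$.
\end{proof}

\section{Background on couplings}

Let $\Omega$ be a coupling of $\Gamma$ and $\Lambda$. Statements about points of $\Omega$ hold almost everywhere, and only countably many subgroups are involved in each argument. We compare subgroups by a pointwise version of Sako's embedding relation \cite{Sak}, itself modelled on Popa's intertwining. It corresponds to stable containment of subgroupoids in \cite{HH}.

Let $H\subseteq\Gamma$ and $L\subseteq\Lambda$ be subgroups. An \emph{$(H,L)$-set} is an $(H\times L)$-invariant Borel set $E\subseteq\Omega$ that meets each $\Lambda$-orbit in finitely many $L$-orbits. The number of these orbits is an $(H\times\Lambda)$-invariant function. Cutting $E$ into countably many pieces, we may always assume that it is bounded. Then $H$ preserves a finite measure on $E/L$, and a fundamental domain for $L$ gives a cocycle $H\times E/L\to L$. Maps on $E/L$ that are equivariant for this cocycle correspond to $H$-invariant, $L$-equivariant maps on $E$.

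We write $H\prec_\omega L$ if $\omega$ lies in the essential union of all $(H,L)$-sets. The relation $L\prec_\omega H$ is defined by exchanging the roles of $\Gamma$ and $\Lambda$. When both hold, $H$ and $L$ are \emph{matched at $\omega$}.

\begin{lemma}\label{lemma:prec}
The following hold, as do the symmetric statements.
\begin{enumerate}[(1)]
\item The relation $H\prec_\omega L$ persists if $H$ is made smaller, if $L$ is made larger, or if either is replaced by a commensurable subgroup.
\item If $H\prec_\omega L$, then $gHg^{-1}\prec_{g\lambda\omega}\lambda L\lambda^{-1}$ for all $g\in\Gamma$ and $\lambda\in\Lambda$.
\item If $H\prec_\omega L_1$ and $H\prec_\omega L_2$, then $H\prec_\omega L_1\cap L_2$.
\item Let $f$ be an $H$-invariant, $L$-equivariant Borel map from an $(H,L)$-set to the finite subsets of a countable $L$-set. Then $H\prec_\omega\mathrm{Stab}_L(y)$ for all $y\in f(\omega)$.
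\item If $H\prec_\omega L\prec_\omega H'$, then $H$ is virtually contained in $H'$. In particular, if $H\prec_\omega\{1\}$, then $H$ is finite.
\item If $H_i$ is matched with $L_i$ at $\omega$ for $i=1,2$, then $H_1\cap H_2$ is matched with $L_1\cap L_2$. The commensurators of $H_1$ in $\Gamma$ and of $L_1$ in $\Lambda$ are also matched at $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), keep the set $E$ when passing to a subgroup of $H$ or to a finite-index subgroup of $L$. Saturate it when passing to an overgroup of $L$ or to a finite-index overgroup of $H$. For (2) translate $E$, and for (3) intersect the two sets. For (4) use $\{\omega:y\in f(\omega)\}$.

For (5), let $E$ be an $(H,L)$-set with $E/L$ of finite measure. Let $E'$ be an $(L,H')$-set meeting each $\Gamma$-orbit in at most $r$ orbits of $H'$. Assume that $E\cap E'$ is not null. As $h$ ranges over $H/(H\cap H')$, the sets $E\cap hE'=h(E\cap E')$ have images of the same positive measure in $E/L$. Each point belongs to at most $r$ of them. So there are finitely many.

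The first half of (6) follows from (1) and (3). For the second, let $E$ be the set where $H_1$ and $L_1$ are matched. By (1) and (2) it is invariant under both commensurators. If $\omega$ and $\lambda\omega$ lie in $E$, then $L_1$ and $\lambda L_1\lambda^{-1}$ are both matched with $H_1$ at $\lambda\omega$, so they are commensurable by (5). Thus $E$ meets each $\Lambda$-orbit in at most one orbit of the commensurator of $L_1$. The same holds with the roles exchanged.
\end{proof}

We will use (1) to (4) without further comment. Let $\mathrm{AComm}(\Gamma)$ be the abstract commensurator of $\Gamma$: its elements are isomorphisms between finite-index subgroups, up to agreement on a finite-index subgroup. The group $\Gamma\times\Gamma$ acts on it by $(g,\lambda)\phi=\ad_\lambda\circ\phi\circ\ad_g^{-1}$.

\begin{theo}[{Kida \cite[Section~3.2]{Kid2}, after Furman \cite{Fur1,Fur2}}]\label{theo:furman}
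Let $\Gamma$ be a countable ICC group such that $\mathrm{AComm}(\Gamma)$ is countable. Assume that every coupling of $\Gamma$ with itself admits a Borel map to $\mathrm{AComm}(\Gamma)$ which is $(\Gamma\times\Gamma)$-equivariant almost everywhere.

Then $\Gamma$ is ME-superrigid, and every free ergodic probability measure-preserving action of $\Gamma$ is OE-superrigid.
\end{theo}

\section{Measure equivalence rigidity of $\Out(G)$}

By Lemma~\ref{lemma:icc} and Theorem~\ref{theo:furman}, the following statement implies Theorem~\ref{ti:main}.

\begin{theo}\label{theo:coupling}
The group $\mathrm{AComm}(\Out(G))$ is countable, and every coupling of $\Out(G)$ with itself admits an almost everywhere equivariant Borel map to it.
\end{theo}

Throughout this section $\Gamma$ and $\Lambda$ are two copies of $\Out(G)$, and $\Omega$ is a coupling between them. Splittings denoted by $S$ are acted on by $\Gamma$, and splittings denoted by $T$ are acted on by $\Lambda$. So $Q_S\subseteq\Gamma$ and $Q_T\subseteq\Lambda$. For $H\subseteq\Gamma$ we put
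\[\Fix(H,\omega)=\{T\in\cals:H\prec_\omega Q_T\}.\]
As a function of $\omega$, this set is $\Lambda$-equivariant and invariant under the normalizer of $H$. We define $\Fix(L,\omega)$ symmetrically for $L\subseteq\Lambda$.

Let $W=(\Omega\times\cals)/\Lambda$. Given a fundamental domain $X$ for $\Lambda$ in $\Omega$, we identify $W$ with the measure space $X\times\cals$. The group $\Gamma$ acts on $W$ through $\Omega$ and preserves its measure.

\subsection{Commuting normal subgroups, after Adams, Kida, Bader--Furman}

\begin{prop}\label{prop:dichotomy}
Let $P\subseteq\Gamma$ have two normal subgroups $P_1,P_2$ with trivial intersection. Let $\Omega_0$ be the $(P\times\Lambda)$-invariant set where $\Fix(P_1,\omega)$ and $\Fix(P_2,\omega)$ are both empty.

Then there is a $P$-invariant, $\Lambda$-equivariant Borel map $\xi$ from $\Omega_0$ to the nonempty finite subsets of $\Delta$. Moreover, if $\Omega_0$ is not null, then:
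\begin{enumerate}[(1)]
\item the measures on $W$ with densities $f_i(x,T)=\mathbf{1}_{\Omega_0}(x)\,\theta_i(\xi(x))(T)$, once normalized, form an almost $P$-invariant sequence;
\item for every $T\in\cals$, the function $\theta_i(\xi(\omega))(T)$ tends to zero in measure on every subset of $\Omega_0$ of finite measure.
\end{enumerate}
\end{prop}

\begin{proof}
For almost every $\omega\in\Omega_0$ there is a free factor system $\calf$ which is maximal among those with $P\prec_\omega\Out(G,\calf)$. It is nonsporadic, because $\Fix(P,\omega)$ is empty. So $\Omega_0$ is covered by countably many $(P,\Out(G,\calf))$-sets $E\subseteq\Omega_0$ on which $\calf$ is maximal in this sense. It is enough to build a $P$-invariant, $\Out(G,\calf)$-equivariant map $\xi$ on one such $E$. Indeed it then yields a map on $\Lambda E$, sending $\omega$ to the finite set $\bigcup_{\lambda^{-1}\omega\in E}\lambda\xi(\lambda^{-1}\omega)$, and these maps can be patched together.

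Let $Y=E/\Out(G,\calf)$, with its finite $P$-invariant measure and its cocycle. Let $\Pi$ be the Poisson boundary of a symmetric generating probability measure on $P$. By Kaimanovich's theorem \cite{Kai}, every equivariant measurable map from $\Pi\times\Pi$ to a separable unitary representation of $P$ is essentially constant. This has two consequences.

First, every $P$-invariant function on $\Pi\times\Pi\times Y$ depends only on the last coordinate. Second, let $I$ be the set of free factor systems strictly larger than $\calf$. Then no invariant subset of $\Pi\times\Pi\times Y$ of positive measure has an equivariant map to $\Prob(I)$. Indeed such a map gives a nonzero invariant vector in $L^2(Y,\ell^2(I))$, whose superlevel sets contradict the maximality of $\calf$.

A free splitting relative to $\calf$ determines a nonempty finite subset of $I$, through its one-edge collapses. So by Theorem~\ref{theo:geometry}(3), every equivariant map from $\Pi\times\Pi\times Y$ to $\Prob(\Delta_\calf)$ takes values in measures supported on at most two points: otherwise their cubes would charge the set of distinct triples. By Theorem~\ref{theo:geometry}(1) and (2), every equivariant map to $\Prob(\calo_\calf)$ gives one to $\Prob(\Delta_\calf)$.

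Let $\pi_i:\Pi\to\Pi_i$ be the factor map to the Poisson boundary of $P/P_i$. The action of a group on its Poisson boundary is amenable \cite{Zim}. Since $P$ embeds in $P/P_1\times P/P_2$, it acts amenably on $\Pi_1\times\Pi_2$ as well as on $\Pi$. So there are equivariant maps from $\Pi\times Y$ and from $\Pi_1\times\Pi_2\times Y$ to $\Prob(\calo_\calf)$. By the above they give equivariant maps $\zeta$ and $\eta$, respectively, to the nonempty finite subsets of $\Delta_\calf$. Furthermore
\begin{equation}\label{eq:two}
\big|\zeta(\beta,y)\cup\zeta(\beta',y)\cup\eta(\pi_1\beta,\pi_2\beta',y)\big|\le 2\quad\text{for almost all }(\beta,\beta',y).
\end{equation}

We claim that $\zeta(\beta,y)$ does not depend on $\beta$, so that it provides the map $\xi$. Otherwise, after restricting to an invariant subset of $Y$ of positive measure, we have $\zeta(\beta,y)\ne\zeta(\beta',y)$ almost everywhere. The cardinality of $\zeta$ depends only on $y$. So by \eqref{eq:two} these two sets are singletons, and $\eta$ is contained in their union. Restricting further, we may assume that $\eta$ almost always contains $\zeta(\beta,y)$; the other case is the same with $P_2$ in place of $P_1$. Then
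\[\zeta(\beta,y)=\eta(\pi_1\beta,\pi_2\beta',y)\cap\eta(\pi_1\beta,\pi_2\beta'',y)\]
almost everywhere. So $\zeta(\beta,y)$ depends only on $(\pi_1\beta,y)$. As $P_1$ acts trivially on $\Pi_1$, the map $\zeta(\beta,\cdot)$ is $P_1$-equivariant for almost every $\beta$. Three generic values of $\beta$ give a $P_1$-equivariant map from $Y$ to triples of distinct points. By Theorem~\ref{theo:geometry}(3), the set $\Fix(P_1,\omega)$ is then nonempty, contrary to the definition of $\Omega_0$. This proves the claim.

Assertion (1) follows from \eqref{eq:theta} and dominated convergence. The functions $f_i$ take values in $[0,1]$ and are bounded in $L^2(W)$, so each of their weak limit points is $P$-invariant. If such a limit were nonzero, a superlevel set would show that $\Fix(P,\omega)\neq\emptyset$ on a part of $\Omega_0$ of positive measure. So $f_i\to0$ weakly, and $f_i(\cdot,T)\to 0$ in $L^1(X)$ for every $T$. Using \eqref{eq:theta} on the translates of $X$, we get (2).
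\end{proof}

\subsection{Splittings that are almost preserved by a group of twists}

In this subsection and the next, we fix a nonseparating splitting $S\in\cals$, with origin group $A$ and terminal group $A'$. We write
\[N=Q_S,\qquad K^-=K_S=\tau(A),\qquad K^+=K_{\bar S}=\bar\tau(A'),\qquad K=K^-K^+.\]

\begin{de}
A pair $(\omega,T)\in\Omega\times\cals$ is \emph{tame} if $Q_T\prec_\omega N$. It is \emph{exceptional} if it is not tame, and $K_T\prec_\omega K$ or $K_{\bar T}\prec_\omega K$.
\end{de}

Both conditions define $N$-invariant subsets of $W$. Notice that
\begin{equation}\label{eq:tame}
\text{if }\Fix(K_T,\omega)\text{ or }\Fix(K_{\bar T},\omega)\text{ equals }\{S,\bar S\},\text{ then }(\omega,T)\text{ is tame.}
\end{equation}
Indeed, since $Q_T$ normalizes $K_T$, the set $\{\omega:\Fix(K_T,\omega)=\{S,\bar S\}\}$ is a $(Q_T,N)$-set. The same goes for $K_{\bar T}$.

Let $(\omega,T)$ be exceptional. Put $H_T=K_T$ if $K_T\prec_\omega K$, and $H_T=K_{\bar T}$ otherwise. There are smallest free factors $C^-=C^-(\omega,T)$ of $A$ and $C^+=C^+(\omega,T)$ of $A'$ such that
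\[H_T\prec_\omega\tau(C^-)\,\bar\tau(C^+).\]
They define maps on the exceptional part of $W$, which are $N$-equivariant through $r_S$ and $r_{\bar S}$ respectively. They are not both trivial, because $H_T$ is infinite. By Lemma~\ref{lemma:projection}(2),
\begin{equation}\label{eq:proper}
C^-\text{ fixes }p_S(S')\text{ and }C^+\text{ fixes }p_{\bar S}(S')\quad\text{for all }S'\in\Fix(H_T,\omega)\setminus\{S,\bar S\}.
\end{equation}
Such an $S'$ exists by \eqref{eq:tame}. So $C^-$ and $C^+$ are proper free factors.

\begin{prop}\label{prop:key}
Let $(m_j)$ be an almost $K^-$-invariant sequence of absolutely continuous probability measures on $W$. Then the set of pairs that are tame, or exceptional with $C^-=\{1\}$, has $m_j$-measure tending to $1$.

If $(m_j)$ is also almost $K^+$-invariant, then the set of tame pairs has measure tending to $1$.
\end{prop}

\begin{proof}
We divide the remaining pairs into three $K^-$-invariant sets, and show that the measure of each tends to zero.

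The first consists of the exceptional pairs with $C^-\neq\{1\}$. Here we apply Corollary~\ref{cor:gap}(2) to the map $C^-$.

The second consists of the pairs that are neither tame nor exceptional, and for which $\Fix(K_T,\omega)$ or $\Fix(K_{\bar T},\omega)$ is nonempty. Send such a pair to the first of these two sets that is nonempty. This is an equivariant map. Its values are not contained in $\{S,\bar S\}$, by \eqref{eq:tame}. They are not $S$-filling, since otherwise $K_T\prec_\omega K$ or $K_{\bar T}\prec_\omega K$. So Proposition~\ref{prop:filling} applies.

The third consists of the pairs for which both sets are empty. Apply Proposition~\ref{prop:dichotomy}, with the roles of $\Gamma$ and $\Lambda$ exchanged, to $Q_T$ and its subgroups $K_T,K_{\bar T}$, for one $T$ in each $\Lambda$-orbit. This gives a $\Gamma$-equivariant map $\xi$ from the third set to the finite subsets of $\Delta$. Suppose that the measure of this set does not tend to zero. Passing to a subsequence and restricting, we may assume that it carries $m_j$. Consider the measures
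\[m_{j,i}=\int\theta_i(\xi(w))\,dm_j(w)\in\Prob(\cals).\]
Fix $j$ and let $i\to\infty$. By \eqref{eq:theta} we have $\limsup_i\|gm_{j,i}-m_{j,i}\|\le\|gm_j-m_j\|$ for all $g\in K^-$. By Proposition~\ref{prop:dichotomy}(2) we have $m_{j,i}(\{S,\bar S\})\to 0$. A diagonal sequence now contradicts Corollary~\ref{cor:gap}(1).

For the last assertion, apply the first to both $S$ and $\bar S$, and recall that $C^-$ and $C^+$ cannot both be trivial.
\end{proof}

\subsection{Matching the stabilizers of nonseparating splittings}

Let $\calp$ be the smallest family of subgroups of $\Out(G)$ that contains all $Q_T$ with $T\in\cals$, and is stable under finite intersections and under $H\mapsto\Comm(H)$. It is countable and invariant under conjugation.

\begin{prop}\label{prop:matching}
For almost every $\omega\in\Omega$, the group $N$ is matched at $\omega$ with a member of $\calp$.
\end{prop}

The proof is contained in the next three lemmas.

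\begin{lemma}\label{lemma:nonempty}
For almost every $\omega$, one of $\Fix(K^-,\omega)$ and $\Fix(K^+,\omega)$ is nonempty.
\end{lemma}

\begin{proof}
Suppose that the set $\Omega_0$ where both are empty is not null. Let $\xi$ be given by Proposition~\ref{prop:dichotomy} for $N$ and its subgroups $K^-,K^+$. Apply Proposition~\ref{prop:key} to the almost $N$-invariant measures of Proposition~\ref{prop:dichotomy}(1). We find $T\in\cals$ such that $Q_T\prec_\omega N$ on a subset of $\Omega_0$ of positive measure. So there is a $(Q_T,N)$-set $E\subseteq\Omega_0$ such that $E/N$ has finite positive measure.

The map $\xi$ descends to a $Q_T$-equivariant map on $E/N$. By \eqref{eq:theta}, the averages of $\theta_i\circ\xi$ over $E/N$ form an almost $Q_T$-invariant sequence in $\Prob(\cals)$. By Proposition~\ref{prop:dichotomy}(2), the mass that they give to $\{T,\bar T\}$ tends to zero. This contradicts Corollary~\ref{cor:gap}(1).
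\end{proof}

The two cases of Lemma~\ref{lemma:nonempty} are exchanged by reversing the orientation of $S$. So we work on the $(N\times\Lambda)$-invariant set where
\[\calt(\omega)=\Fix(K^-,\omega)\]
is nonempty. The map $\calt$ is $N$-invariant and $\Lambda$-equivariant. The pairs $(\omega,T)$ with $T\in\calt(\omega)$ form a subset of $W$ which is a countable union of $K^-$-invariant sets of finite measure, namely the images of $E\times\{T\}$ for $(K^-,Q_T)$-sets $E$. Apply Proposition~\ref{prop:key} to constant sequences. We find that for every $T\in\calt(\omega)$, the pair $(\omega,T)$ is either tame, or exceptional with $C^-=\{1\}$ and hence $C^+\ne\{1\}$.

\begin{lemma}\label{lemma:exceptional}
For almost every $\omega$ such that $(\omega,T)$ is exceptional for some $T\in\calt(\omega)$, the group $K^-$ is matched at $\omega$ with a member of $\calp$.
\end{lemma}

\begin{proof}
Let $\calc(\omega)$ be the set of all subgroups $C^+(\omega,T)$, where $T\in\calt(\omega)$ and $(\omega,T)$ is exceptional. The map $\calc$ is $\Lambda$-invariant and $N$-equivariant. Apply the Poincar\'e recurrence theorem to the twists $\bar\tau_z$ acting on $\Omega/\Lambda$. For almost every $\omega$, all $C\in\calc(\omega)$ and all $z\in A'$, we get $z^mCz^{-m}\in\calc(\omega)$ for infinitely many $m\ge1$.

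Fix $C\in\calc(\omega)$. It is the stabilizer of a unique vertex $v$ in the Bass--Serre tree of a decomposition $A'=C\ast C'$. Choose a finite generating set of $A'$ made of hyperbolic elements $z$, and for each $z$ two exponents $m$ as above. If $\psi\in\Aut(A')$ preserves $C$ and all these groups $z^mCz^{-m}$, then $\psi(z)^mv=z^mv$. So $\psi=1$ by Lemma~\ref{lemma:two-powers}.

Thus there is a finite set $F\subseteq\calt(\omega)$, giving exceptional pairs, such that only the identity of $A'$ preserves all the groups $C_T=C^+(\omega,T)$ with $T\in F$. In particular these groups do not lie in a common proper free factor, since such a factor is fixed pointwise by a nontrivial automorphism. By \eqref{eq:proper},
\begin{equation}\label{eq:only}
\bigcap_{T\in F}\Fix(H_T,\omega)=\{S,\bar S\}.
\end{equation}

Let $D=\bigcap_{T\in F}Q_T\in\calp$. Then $K^-\prec_\omega D$. To prove the converse, fix the data $F$, $(H_T)$ and $(C_T)$, for which there are countably many possibilities. Let $E$ be the set of all $\omega\in\Omega$ such that \eqref{eq:only} holds and, for each $T\in F$, the group $C_T$ is the smallest free factor of $A'$ with $H_T\prec_\omega K^-\bar\tau(C_T)$. This set is $K^-$-invariant. It is $D$-invariant because $D$ normalizes each $H_T$.

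Suppose that $\omega$ and $g\omega$ lie in $E$, with $g\in\Gamma$. By \eqref{eq:only}, the element $g$ preserves $\{S,\bar S\}$. If $g\in N$, then $r_{\bar S}(g)$ preserves each $C_T$, so $g\in\ker r_{\bar S}=K^-$. Hence $E$ meets each $\Gamma$-orbit in at most two $K^-$-orbits, and $D\prec_\omega K^-$ on $E$.
\end{proof}

\begin{lemma}\label{lemma:all-tame}
For almost every $\omega$ such that $\calt(\omega)\neq\emptyset$ and all pairs $(\omega,T)$ with $T\in\calt(\omega)$ are tame, the group $N$ is matched at $\omega$ with some $Q_T$.
\end{lemma}

\begin{proof}
We first prove the following claim.
\begin{quote}
$(\ast\ast)$ If $T,T'\in\calt(\omega)$ and the origin group $B$ of $T$ is not elliptic in $T'$, then $K^-\prec_\omega\ker r_T$.
\end{quote}
Here $\tau$ denotes the twists of $T$. As $(\omega,T)$ is tame, $\omega$ lies in a $(Q_T,N)$-set $E$, and $\calt$ descends to a $Q_T$-equivariant map on $E/N$. By Poincar\'e recurrence, for every $z\in B$ we have $\tau_z^mT'\in\calt(\omega)$ for infinitely many $m\ge 1$. Choose a finite generating set of $B$ made of elements $z$ that are hyperbolic in $T'$, and two such exponents $m$ for each $z$. Let $D$ be the common stabilizer of $T$, $T'$ and these splittings $\tau_z^mT'$. Then $K^-\prec_\omega D$.

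Let $\Phi\in D$ and $\psi=r_T(\Phi)$. We have $\tau_{\psi(z)}^mT'=\Phi\tau_z^m\Phi^{-1}T'=\tau_z^mT'$. By Lemma~\ref{lemma:projection}(1), the elements $\psi(z)^m$ and $z^m$ agree on $p_T(T')$. Lemma~\ref{lemma:two-powers} gives $\psi=1$, which proves $(\ast\ast)$.

Now let $T\in\calt(\omega)$, and suppose that $\calt(\omega)$ contains some $T'\notin\{T,\bar T\}$. By Lemma~\ref{lemma:stab}(4) we can orient $T$ so that its origin group $B$ is not elliptic in $T'$. Then $K^-\prec_\omega\ker r_T$. If $T$ is nonseparating, the same holds for $\bar T$. This gives $K^-\prec_\omega\{1\}$, which is absurd.

So $T$ is a splitting $G=B\ast B'$, and $\ker r_T$ is the group $\Aut(B')$, extended by the identity on $B$. Since $B$ is noncyclic and not elliptic in $T'$, it has a nontrivial decomposition $B=B_1\ast B_2$. Let $T''\in\cals$ be the splitting $(B'\ast B_1)\ast B_2$, or the associated nonseparating splitting if $B_2$ is cyclic, with origin group $B'\ast B_1$. The group $\ker r_T$ fixes $T''$, so $T''\in\calt(\omega)$. Moreover $r_{T''}$ is injective on $\ker r_T$. But $B'\ast B_1$ is not elliptic in $T$, so $(\ast\ast)$ gives $K^-\prec_\omega\ker r_{T''}$. Again $K^-\prec_\omega\{1\}$, a contradiction.

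Therefore $\calt(\omega)=\{T,\bar T\}$. As $\calt$ is $N$-invariant, this gives $N\prec_\omega Q_T$. Tameness gives $Q_T\prec_\omega N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:matching}]
By Lemma~\ref{lemma:nonempty}, and up to reversing $S$, one of Lemmas~\ref{lemma:exceptional} and~\ref{lemma:all-tame} applies at almost every point. In the second case we are done. In the first case $K^-$ is matched with some $D\in\calp$. Then $N$ is matched with $\Comm(D)\in\calp$, by Lemmas~\ref{lemma:prec}(6) and~\ref{lemma:icc}(2).
\end{proof}

\subsection{Finitely many splittings determine all others}

This subsection is purely algebraic. A family $\call$ of subgroups of $\Out(G)$ is \emph{closed} if it is stable under passing to commensurable subgroups, under finite intersections, and under $H\mapsto\Comm(H)$.

\begin{prop}\label{prop:finite}
There is a finite set $F_0$ of nonseparating splittings with the following property. Every closed family that contains $Q_S$ for all $S\in F_0$ contains $Q_S$ for all nonseparating $S\in\cals$.
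\end{prop}

We first pass from stabilizers to cyclic groups of twists.

\begin{lemma}\label{lemma:cyclic}
Let $S$ be the nonseparating splitting $G=A\ast\langle t\rangle$, and let $u\in A$ be primitive. Then $\langle\tau_u\rangle$ has finite index in a finite intersection of stabilizers of nonseparating splittings.
\end{lemma}

\begin{proof}
Write $A=\langle u\rangle\ast\langle x\rangle\ast D$. Put $C_1=\langle u\rangle\ast D$ and $C_2=\langle u\rangle\ast xDx^{-1}$, so that $C_1\cap C_2=\langle u\rangle$. Let $S_i$ be the nonseparating splitting with vertex group $C_i\ast\langle t\rangle$. It is fixed by $\tau(C_i)$. The stabilizer of $p_S(S_i)$ in $A$ is therefore a proper free factor containing $C_i$, so it equals $C_i$.

Let $\calt$ be the union of the $K_{\bar S}$-orbits of $S_1$ and $S_2$. It is fixed pointwise by $\tau_u$. By Proposition~\ref{prop:filling}, applied to $\bar S$ and the Dirac mass at $\calt$, it is $S$-filling. So some finite set $F\subseteq\calt$ has pointwise stabilizer virtually contained in $K_SK_{\bar S}$. Add to $F$ the splittings $S_1$, $S_2$ and $\bar\tau_bS_1$, where $b$ does not fix $p_{\bar S}(S_1)$. Suppose that $\tau_a\bar\tau_{a'}$ fixes $F$ pointwise. By Lemma~\ref{lemma:projection}, the element $a'$ fixes two distinct points of a tree with trivial edge stabilizers, so $a'=1$. By the same lemma $a\in C_1\cap C_2=\langle u\rangle$.
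\end{proof}

A \emph{marking} of $G$, or of a free factor of $G$, is a Grushko decomposition together with a finite symmetric generating set of nontrivial elements for each noncyclic factor. Its \emph{letters} are the two generators of each infinite cyclic factor. Its \emph{symbols} are the letters and the chosen generators. Its \emph{frame} is the finite set formed by the letters $x$ and the products $xs$, where $x$ is a letter and $s\neq x^{\pm1}$ is a symbol. The frame is a generating set made of primitive elements.

By the theorem of Fouxe-Rabinovitch on generators of the automorphism group of a free product \cite{FR}, any two markings are related by a sequence of the following moves:
\begin{enumerate}[(M1)]
\item replace a letter $x$ by $xs$, where $s\neq x^{\pm1}$ is a symbol;
\item conjugate a noncyclic factor by a symbol which does not belong to it;
\item change the generating set of a noncyclic factor.
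\end{enumerate}

Fix a closed family $\call$. We say that a nonseparating splitting $S$ is \emph{recognized} if $\call$ contains $Q_S$, and contains $\langle\tau_u\rangle$ and $\langle\bar\tau_{u'}\rangle$ for all primitive elements $u$ of the origin group and $u'$ of the terminal group.

\begin{lemma}\label{lemma:local}
Suppose that $\call$ contains $\langle\tau_u\rangle$ for all $u$ in some frame of the origin group $A$ of a nonseparating splitting $S$, and that the same holds for $\bar S$. Then $S$ is recognized.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:icc}, the groups $K_S$, $K_{\bar S}$ and $Q_S$ belong to $\call$. Call a primitive element $u\in A$ \emph{known} if $\langle\tau_u\rangle\in\call$. By symmetry, it is enough to show that all primitive elements of $A$ are known.

Let $u,v$ be known elements that form a basis of a rank two free factor, so that $A=\langle u,v\rangle\ast A_1$. The group $Z$ of all $\Phi\in Q_S$ such that $r_S(\Phi)$ fixes $u$ and $v$ has finite index in $Q_S\cap\Comm\langle\tau_u\rangle\cap\Comm\langle\tau_v\rangle$. So $Z\in\call$. We claim that
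\[K_S\cap\Comm(Z)=\tau(\langle u,v\rangle).\]
The right-hand side centralizes $Z$. Conversely, suppose that $\tau_a$ commensurates $Z$. Then a finite-index subgroup of $r_S(Z)$ fixes $aua^{-1}$ and $ava^{-1}$. It fixes $a$, because $\langle u,v\rangle$ has trivial centralizer. For some $m\geq 1$, this subgroup contains the automorphism which is the identity on $\langle u,v\rangle$ and conjugates $A_1$ by $u^m$. Normal forms show that this automorphism fixes only the elements of $\langle u,v\rangle$. The claim follows, and $\tau(\langle u,v\rangle)\in\call$.

Two distinct rank two free factors that contain a primitive element $w$ intersect in $\langle w\rangle$. We deduce the following rule.
\begin{quote}
If $w=u\cdot v=u'\cdot v'$, where $\{u,v\}$ and $\{u',v'\}$ are bases of distinct rank two free factors and consist of known elements, then $w$ is known.
\end{quote}

Consider a marking of $A$ whose frame is known. Since $n\ge4$, it has at least three cyclic factors. Below, $x,y,z$ are letters from three distinct cyclic factors, $s\notin\{x^{\pm1},y^{\pm1}\}$ is a symbol, and $g,h$ are symbols that are not letters. Inverses of known elements are known. So the rule shows, line by line, that the following elements are known:
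\begin{alignat*}{2}
xsy&=(xs)\cdot y&&=x\cdot(sy),\\
xyy&=(xy)\cdot y&&=(xyz)\cdot(z^{-1}y),\\
xyg&=x\cdot(yg)&&=(xyz)\cdot(z^{-1}g),\\
xgh&=(xgy)\cdot(y^{-1}h)&&=(xgz)\cdot(z^{-1}h),\\
y^{\pm1}xy&=(y^{\pm1}x)\cdot y&&=(y^{\pm1}xz)\cdot(z^{-1}y),\\
gxh&=(gxy)\cdot(y^{-1}h)&&=(gxz)\cdot(z^{-1}h).
\end{alignat*}
Up to inversion and cancellation, this covers all elements $xss'$ and $s'xs$, where $x$ is a letter and $s,s'\neq x^{\pm1}$ are symbols. Hence the frame remains known after a move (M1).

By iteration, $xw$ is known whenever $x$ is a letter and $w$ lies in the free product of the other factors. This deals with (M3). It also deals with the new frame elements $xg'$ after a move (M2), where $g'=sgs^{-1}$, except when $s=x^{\pm1}$. In that case we apply the rule to $xg'=(xy)\cdot(y^{-1}g')=(xz)\cdot(z^{-1}g')$. So all frames are known. Every primitive element is a letter of some marking, which concludes the proof.
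\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Given a marking of $G$ and a letter $t$, let $A_t$ be the free product of the factors other than $\langle t\rangle$. Let $S_t$ be the nonseparating splitting $A_t\ast\langle t\rangle$. Then $S_{t^{-1}}=\bar S_t$, and the twists of $S_t$ are the automorphisms $t\mapsto at$ with $a\in A_t$.

Fix one marking. By Lemmas~\ref{lemma:cyclic} and~\ref{lemma:local}, there is a finite set $F_0$ such that all its splittings $S_t$ are recognized as soon as $\call$ contains the stabilizers of the elements of $F_0$. Every nonseparating splitting is some $S_t$ for some marking. A move changes none of the subgroups $A_t$, except for $A_s$ when the symbol $s$ in (M1) or (M2) is a letter. So it suffices to prove the following: \emph{if $S_t$ is recognized for all letters $t\ne x^{\pm1}$ of a marking, then so is $S_x$.}

Let $u$ belong to the frame of the induced marking of $A_x$. It involves at most two cyclic factors. Since $n\ge 4$, there is a letter $t\neq x^{\pm1}$ such that $u$ lies in $C=A_x\cap A_t$. We have $A_t=C\ast\langle x\rangle$. Let $e$ be the base edge of $S_t$, and let $J$ be the group of all $\Phi\in Q_{S_t}$ such that $\Phi_e$ fixes $C$ and $tCt^{-1}$ pointwise and fixes $x^{-1}ux$. The element $x^{-1}ux$ is primitive in $A_t$, and $C$ is generated by finitely many primitive elements. So $J$ has finite index in the intersection of $Q_{S_t}$ with finitely many commensurators of cyclic groups of primitive twists of $S_t$ and $\bar S_t$. As $S_t$ is recognized, $J\in\call$.

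Let $\Phi\in J$. We have $\Phi_e(t)=ta$ with $a\in A_t$. The element $a$ centralizes $C$, so $a=1$. Since $\Phi_e$ restricts to an automorphism of $C\ast\langle x\rangle$ which is the identity on $C$, we have $\Phi_e(x)=cx^{\pm1}c'$ with $c,c'\in C$. By normal forms, such an automorphism fixes $x^{-1}ux$ exactly when the sign is positive, $c'=1$ and $c\in\langle u\rangle$. So $J$ is generated by the twist $x\mapsto ux$.

The same argument applies to the letter $x^{-1}$. By Lemma~\ref{lemma:local}, the splitting $S_x$ is recognized.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{theo:coupling}]
We start with an observation: \emph{if $g\in\Out(G)$ commensurates $Q_S$ for all nonseparating $S$, then $g=1$.} Indeed, by Corollary~\ref{cor:gap}(1), the only splittings with finite $Q_S$-orbit are $S$ and $\bar S$. So $g$ preserves every pair $\{S,\bar S\}$. The elements with this property form a normal subgroup. By Lemma~\ref{lemma:cyclic} it is virtually contained in every $\langle\tau_u\rangle$ with $u$ primitive, so it is finite. It is trivial because $\Out(G)$ is ICC.

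Let $\Omega$ be a coupling of $\Gamma$ and $\Lambda$. By Proposition~\ref{prop:matching}, for almost every $\omega$ and every nonseparating $S$, the group $Q_S$ is matched at $\omega$ with a member of $\calp$. By Lemma~\ref{lemma:prec}(5), the commensurability class $\alpha_\omega(S)$ of this member is well defined. We have
\[\alpha_{g\lambda\omega}(S)=\lambda\,\alpha_\omega(g^{-1}S)\,\lambda^{-1}\qquad(g\in\Gamma,\ \lambda\in\Lambda).\]

Let $\omega,\omega'$ be generic points of two such couplings, possibly equal. Consider the subgroups that are commensurable to a member of $\calp$ which is matched, at $\omega$ and at $\omega'$, with the same member of $\calp$. By Lemma~\ref{lemma:prec}(6) they form a closed family. By Proposition~\ref{prop:finite}, if $\alpha_\omega$ and $\alpha_{\omega'}$ agree on $F_0$, then they are equal. Since $\calp$ is countable, the maps $\alpha_\omega$ range over a countable set which does not depend on the coupling.

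Let $\alpha$ be such that $\Omega_\alpha=\{\omega:\alpha_\omega=\alpha\}$ has positive measure. Let $D\subseteq\Gamma\times\Lambda$ be the stabilizer of $\alpha$, and let $\Gamma_1$ and $\Lambda_1$ be its projections. As $g$ ranges over $\Gamma/\Gamma_1$, the sets $g\Lambda\Omega_\alpha$ are disjoint, and their images in $\Omega/\Lambda$ have the same positive measure. So $\Gamma_1$ has finite index in $\Gamma$. Likewise $\Lambda_1$ has finite index in $\Lambda$.

If $(g,1)\in D$, then $Q_S$ and $Q_{gS}$ are matched with the same subgroup, for every nonseparating $S$. So they are commensurable, and $g=1$ by the observation. Hence the $\Gamma$-translates of $\Omega_\alpha$ are disjoint, and $\Omega_\alpha$ has finite measure. The group $D\cap\Lambda$ acts freely on $\Omega_\alpha$ with a fundamental domain, so it is finite. It is normal in $\Lambda_1$, so it is trivial because $\Lambda$ is ICC.

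Thus $D$ is the graph of an isomorphism $\phi_\alpha:\Gamma_1\to\Lambda_1$. Translating $\alpha$ by $(g,\lambda)$ conjugates $D$, so it replaces $\phi_\alpha$ by $\ad_\lambda\circ\phi_\alpha\circ\ad_g^{-1}$. Therefore $\omega\mapsto\phi_{\alpha_\omega}$ is the required equivariant Borel map.

It remains to prove countability. An isomorphism $\phi:\Gamma_1\to\Lambda_1$ between finite-index subgroups defines a coupling, namely the quotient of $\Gamma\times\Lambda$ by the graph of $\phi$, with the counting measure. At its base point, $Q_S$ is matched with $\phi(Q_S\cap\Gamma_1)$. So there are only countably many possibilities for the map sending $S$ to the commensurability class of $\phi(Q_S\cap\Gamma_1)$.

This map determines the class of $\phi$ in $\mathrm{AComm}(\Out(G))$. To see this, it is enough to treat the case where $\phi$ preserves the commensurability class of every $Q_S$. Then $\phi(g)Q_S\phi(g)^{-1}$ is commensurable to $gQ_Sg^{-1}$ for all $g\in\Gamma_1$ and all nonseparating $S$. By the observation, $\phi(g)=g$.
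\end{proof}

\section{Applications}

\subsection{Mapping class groups of closed $3$-manifolds}

\begin{proof}[Proof of Corollary~\ref{ci:manifold}]
We have $\pi_1(M)=G_1\ast\dots\ast G_k\ast F_n$ with $n\ge4$, where the $G_i$ are the fundamental groups of the aspherical prime summands. Consider the homomorphism from the orientation-preserving mapping class group of $M$ to $\Out(\pi_1(M))$. Its kernel is generated by twists along spheres, and is finite \cite[Section~2]{HW}.

Its image has finite index \cite{McC}. Indeed, transvections and conjugations of factors are realized by slide homeomorphisms. By geometrization, every degree one automorphism of $G_i$ is realized by a homeomorphism of the corresponding summand. By \cite{FR}, these automorphisms generate a finite-index subgroup.

So $\Mod(M)$ is virtually isomorphic to $\Out(\pi_1(M))$, which is ME-superrigid by Theorem~\ref{ti:main}.
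\end{proof}

\subsection{Orbit equivalence rigidity}

Consider two free ergodic probability measure-preserving actions of countable groups. They are \emph{stably orbit equivalent} if their orbit relations become isomorphic after restriction to subsets of positive measure and rescaling. They are \emph{virtually conjugate} if, after dividing by finite normal subgroups, they are induced from conjugate actions of finite-index subgroups. An action is \emph{OE-superrigid} if every free ergodic probability measure-preserving action that is stably orbit equivalent to it is virtually conjugate to it.

\begin{proof}[Proof of Corollary~\ref{ci:oe}]
The group $\Out(G_0\ast F_n)$ satisfies the hypotheses of Theorem~\ref{theo:furman}, by Lemma~\ref{lemma:icc} and Theorem~\ref{theo:coupling}.
\end{proof}

\footnotesize
\begin{thebibliography}{GHL22}

\bibitem[Ada94]{Ada} S.~Adams. Indecomposability of equivalence relations generated by word hyperbolic groups. \emph{Topology} 33 (1994).

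\bibitem[BF14]{BF} U.~Bader and A.~Furman. Boundaries, rigidity of representations, and Lyapunov exponents. \emph{Proceedings of the ICM}, Seoul, 2014.

\bibitem[BGH22]{BGH} M.~Bestvina, V.~Guirardel and C.~Horbez. Boundary amenability of $\Out(F_N)$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).

\bibitem[CK15]{CK} I.~Chifan and Y.~Kida. OE and $W^*$ superrigidity results for actions by surface braid groups. \emph{Proc. Lond. Math. Soc.} 111 (2015).

\bibitem[FH07]{FH} B.~Farb and M.~Handel. Commensurations of $\Out(F_n)$. \emph{Publ. Math. IH\'ES} 105 (2007).

\bibitem[FR40]{FR} D.~I.~Fouxe-Rabinovitch. \"Uber die Automorphismengruppen der freien Produkte I, II. \emph{Mat. Sbornik} 8 (1940) and 9 (1941).

\bibitem[Fur99a]{Fur1} A.~Furman. Gromov's measure equivalence and rigidity of higher rank lattices. \emph{Ann. of Math.} 150 (1999).

\bibitem[Fur99b]{Fur2} A.~Furman. Orbit equivalence rigidity. \emph{Ann. of Math.} 150 (1999).

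\bibitem[Gro93]{Gro} M.~Gromov. Asymptotic invariants of infinite groups. In \emph{Geometric group theory, Vol.~2}, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem[Gui05]{Gui} V.~Guirardel. C\oe ur et nombre d'intersection pour les actions de groupes sur les arbres. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 38 (2005).

\bibitem[GH21]{GH2} V.~Guirardel and C.~Horbez. Measure equivalence rigidity of $\Out(F_N)$. arXiv:2103.03696.

\bibitem[GH22]{GH1} V.~Guirardel and C.~Horbez. Boundaries of relative factor graphs and subgroup classification for automorphisms of free products. \emph{Geom. Topol.} 26 (2022).

\bibitem[GHL22]{GHL} V.~Guirardel, C.~Horbez and J.~L\'ecureux. Cocycle superrigidity from higher rank lattices to $\Out(F_N)$. \emph{J. Mod. Dyn.} 18 (2022).

\bibitem[HaW10]{HW} A.~Hatcher and N.~Wahl. Stabilization for mapping class groups of $3$-manifolds. \emph{Duke Math. J.} 155 (2010).

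\bibitem[HH21]{HH} S.~Hensel and C.~Horbez. Measure equivalence rigidity of the handlebody groups. arXiv:2111.10064.

\bibitem[Hor17]{Hor} C.~Horbez. The boundary of the outer space of a free product. \emph{Israel J. Math.} 221 (2017).

\bibitem[HoW20]{HoW} C.~Horbez and R.~D.~Wade. Commensurations of subgroups of $\Out(F_N)$. \emph{Trans. Amer. Math. Soc.} 373 (2020).

\bibitem[Kai03]{Kai} V.~A.~Kaimanovich. Double ergodicity of the Poisson boundary and applications to bounded cohomology. \emph{Geom. Funct. Anal.} 13 (2003).

\bibitem[Kid10]{Kid1} Y.~Kida. Measure equivalence rigidity of the mapping class group. \emph{Ann. of Math.} 171 (2010).

\bibitem[Kid11]{Kid2} Y.~Kida. Rigidity of amalgamated free products in measure equivalence. \emph{J. Topol.} 4 (2011).

\bibitem[Lev05]{Lev} G.~Levitt. Automorphisms of hyperbolic groups and graphs of groups. \emph{Geom. Dedicata} 114 (2005).

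\bibitem[McC90]{McC} D.~McCullough. Topological and algebraic automorphisms of $3$-manifolds. In \emph{Groups of self-equivalences and related topics}, Lecture Notes in Math. 1425, 1990.

\bibitem[MS06]{MS} N.~Monod and Y.~Shalom. Orbit equivalence rigidity and bounded cohomology. \emph{Ann. of Math.} 164 (2006).

\bibitem[OW80]{OW} D.~Ornstein and B.~Weiss. Ergodic theory of amenable group actions. I. The Rohlin lemma. \emph{Bull. Amer. Math. Soc.} 2 (1980).

\bibitem[Sak09]{Sak} H.~Sako. Measure equivalence rigidity and bi-exactness of groups. \emph{J. Funct. Anal.} 257 (2009).

\bibitem[Sco98]{Sco} P.~Scott. The symmetry of intersection numbers in group theory. \emph{Geom. Topol.} 2 (1998).

\bibitem[Zim78]{Zim} R.~J.~Zimmer. Amenable ergodic group actions and an application to Poisson boundaries of random walks. \emph{J. Funct. Anal.} 27 (1978).

\end{thebibliography}

\end{document}
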